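\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\renewcommand*{\thesubsection}{\thesection.\alph{subsection}}
\newtheorem{thmtitle}{Theorem}
\newtheorem{cortitle}[thmtitle]{Corollary}
\newtheorem{proptitle}[thmtitle]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{definition}[prop]{Definition}
\newtheorem{rmq}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\title{Expanding absolutely continuous invariant measures\\ for $\mathcal C^r$ maps in any dimension}
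\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textsc{Abstract:}
Let $f$ be a $\mathcal C^r$ map of a compact manifold, with $r>1$ and with an arbitrary critical set. We give a condition on individual orbits that holds on a set of positive Lebesgue measure if and only if $f$ has an absolutely continuous invariant probability with only positive Lyapunov exponents. Almost every orbit satisfying it lies in the basin of an ergodic measure of this kind. In dimension one, this replaces Delplanque's global threshold $R(f)/r$ by $1/r$ times the exponent of an empirical measure of the orbit. In every dimension, it gives the sharp threshold $R(f)/r$ for non-uniformly expanding points. For $\mathcal C^\infty$ maps, it removes the slow recurrence and non-degeneracy assumptions from the theorem of Alves, Bonatti and Viana.

\tableofcontents

\section{Introduction}

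Let $f$ be a differentiable map of a compact Riemannian manifold $M$ of dimension $d\ge1$, possibly with boundary, and let $\Leb$ be the normalized volume. The statistics of the orbit of a point $x$ are recorded by its empirical measures $\mu_n^x=\frac1n\sum_{i<n}\delta_{f^ix}$. The \emph{basin} $\cB(\mu)$ of an invariant probability $\mu$ consists of the points $x$ for which $\mu_n^x\to\mu$ in the weak-$*$ topology. An ergodic absolutely continuous invariant probability (ACIP) has a basin of positive Lebesgue measure, so it governs an observable set of orbits. Viana \cite{Via} conjectured that non-zero Lyapunov exponents at almost every point force the existence of an SRB measure. When all directions are expanded, this becomes a question about ACIPs, and we study it for maps with critical points.

In dimension one, expansion is measured by $\chi(x)=\limsup_n\frac1n\log|(f^n)'(x)|$. Ledrappier \cite{Led} obtained ACIPs for maps with non-degenerate critical points, assuming that $\chi$ is positive and that the orbits have regular asymptotics. Keller \cite{Kel90} needed only the positivity of $\chi$, for multimodal maps with negative Schwarzian derivative. Delplanque adapted Burguet's work on surface diffeomorphisms \cite{Bur24} (see also \cite{BCS}) and removed all assumptions on the critical set. Here $R(f)=\lim_n\frac1n\log^+\|(f^n)'\|_\infty$.

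\begin{thm*}[Delplanque, \cite{Del}]
Let $f$ be a $\mathcal C^r$ map of the interval or the circle, $r>1$. Almost every $x$ with $\chi(x)>R(f)/r$ lies in the basin of an ergodic ACIP whose exponent is $\chi(x)$. For each $\delta>0$, finitely many of these measures suffice for the set $\{\chi>R(f)/r+\delta\}$.
\end{thm*}

In higher dimension, Alves, Bonatti and Viana \cite{ABV} built ACIPs for non-uniformly expanding maps, and Pinheiro \cite{Pin} weakened their expansion hypothesis from a lower limit to an upper limit. Both results require that
\begin{itemize}
\item[i)] the critical set is non-degenerate, so that the derivative behaves like a power of the distance to it;
\item[ii)] typical orbits have slow recurrence to the critical set.
\end{itemize}
Solano \cite{Sol} asked to what extent ii) is needed, and removed it for partially hyperbolic skew products whose fibre maps have non-positive Schwarzian derivative. More recently, Ben Ovadia and Burguet \cite{BB} proved a version of Viana's conjecture in every dimension for diffeomorphisms. Delplanque and Li \cite{DL} allow arbitrary critical sets in every dimension, in a study of measures of maximal entropy under a large entropy assumption.

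We improve Delplanque's theorem in two ways. We replace the threshold $R(f)/r$ by a condition on the orbit itself, which is also necessary for the existence of the measures. We also allow any dimension, still with no hypothesis on the critical set.

\medskip
We need some notation. For a real number $r>1$, a map is $\mathcal C^r$ if it is $\mathcal C^{\lfloor r\rfloor}$ and its derivative of order $\lfloor r\rfloor$ is $(r-\lfloor r\rfloor)$-H\"older. Singular values are written $s_1\ge s_2\ge\cdots$, and $\log0=-\infty$. By Oseledets' theorem \cite{Rue}, the limits $\chi_j=\lim_n\frac1n\log s_j(D_xf^n)\in[-\infty,\infty)$ exist almost everywhere for any invariant probability $\mu$. They are constants $\chi_j(\mu)$ if $\mu$ is ergodic. We call $\mu$ \emph{expanding} if $\chi_d>0$ $\mu$-almost everywhere. An ergodic measure $\mu$ \emph{describes} a point $x$ if
$$x\in\cB(\mu)\qquad\text{and}\qquad \lim_n\tfrac1n\log s_j(D_xf^n)=\chi_j(\mu)\quad\text{for }1\le j\le d.$$

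For $p\ge1$, let $m_p(x)=s_d(D_xf^p)$ be the smallest expansion of $f^p$ at $x$. For $L\ge0$, we penalize the very small values of $m_p$ by setting
\begin{equation}\label{eq:Phi}
\Phi_{p,L}=\log m_p-\frac1{r-1}\log^+\frac{e^{-pL}}{m_p}
=\frac{r\log m_p-\max(\log m_p,-pL)}{r-1}.
\end{equation}
We then define
$$\lambda_p(x)=\limsup_{n\to\infty}\frac1{np}\sum_{i<n}\log m_p(f^{ip}x),\qquad
\Lambda_{p,L}(x)=\limsup_{n\to\infty}\frac1{np}\sum_{i<n}\Phi_{p,L}(f^{ip}x),$$
and $\lambda=\sup_p\lambda_p$, $\Lambda=\sup_{p,L}\Lambda_{p,L}$. The inequality $\lambda(x)>0$ is the non-uniform expansion condition of \cite{Pin} for some iterate of $f$. If $d=1$, then $\lambda_p=\chi$ for all $p$.

\begin{thmtitle}\label{thm:main}
Let $f:M\to M$ be a $\mathcal C^r$ map with $r>1$. There is an at most countable family of ergodic expanding ACIPs such that:
\begin{itemize}
\item Lebesgue-almost every $x$ with $\Lambda(x)>0$ is described by one of them;
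\item for all $p\ge1$, $L\ge0$ and $\delta>0$, finitely many of them describe Lebesgue-almost all points of $\{\Lambda_{p,L}>\delta\}$.
\end{itemize}
Moreover, $f$ has an expanding ACIP if and only if $\Leb(\Lambda>0)>0$.
\end{thmtitle}

In any dimension, put $R(f)=\limsup_p\frac1p\log^+\max_Mm_p$. This agrees with the previous definition when $d=1$, and it is at most the growth rate $\lim_p\frac1p\log^+\|Df^p\|_\infty$.

\begin{cortitle}\label{cor:R}
Let $f:M\to M$ be a $\mathcal C^r$ map with $r>1$. Lebesgue-almost every $x$ with $\lambda(x)>R(f)/r$ is described by an ergodic expanding ACIP. For all $q\ge1$ and $\delta>0$, finitely many such measures suffice for $\{\lambda_q>R(f)/r+\delta\}$.
\end{cortitle}

The case $d=1$ is Delplanque's theorem. In that case Theorem \ref{thm:main} gives more: the constant $R(f)$ can be replaced by the exponent of a measure that the orbit actually sees.

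\begin{cortitle}\label{cor:1d}
Let $f$ be a $\mathcal C^r$ map of the interval or the circle, $r>1$. Consider the points $x$ for which there are a sequence $n_k\to\infty$ and a measure $\nu$ with
$$\mu^x_{n_k}\to\nu\qquad\text{and}\qquad\lim_{k\to\infty}\frac1{n_k}\log|(f^{n_k})'(x)|>\frac1r\int\log|f'|\,d\nu .$$
Lebesgue-almost every such point is described by an ergodic ACIP with positive exponent.
\end{cortitle}

The integral is never larger than $R(f)$. Moreover, the condition holds at typical points of every ergodic ACIP with positive exponent, including those with exponent at most $R(f)/r$, which the threshold of \cite{Del} cannot detect.

For smooth maps, neither i) nor ii) is needed.

\begin{cortitle}\label{cor:smooth}
Let $f:M\to M$ be a $\mathcal C^\infty$ map. Lebesgue-almost every $x$ with $\lambda(x)>0$ is described by an ergodic expanding ACIP, and finitely many such measures suffice for each set $\{\lambda_q>\delta\}$, $\delta>0$. The map has an expanding ACIP if and only if $\Leb(\lambda>0)>0$.
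\end{cortitle}

The proof also bounds the number of measures. The $\mathcal C^r$ norm below is defined in section \ref{ssec:seminorm}.

\begin{proptitle}\label{prop:count}
Assume that $M$ has no boundary. Given $r>1$, $p\ge1$, $L\ge0$, $\delta>0$ and $\Gamma\ge1$, there is a constant $C$ with the following property. If $f$ is $\mathcal C^r$ and $\|Df\|_\infty\le\Gamma$, then at most
$$C\,\|f\|_{\mathcal C^r}^{d/(r-1)}$$
ergodic ACIPs have a basin meeting $\{\Lambda_{p,L}>\delta\}$ in positive Lebesgue measure. This applies in particular to the subset $\{\lambda_p>\frac1r\log\Gamma+\delta\}$ of $\{\Lambda_{p,0}>\delta\}$.
\end{proptitle}

The bound in \cite{Del} is explicit, but it involves a power of the $\mathcal C^r$ norm that tends to infinity as $\delta\to0$. Our constant is not explicit, but the power $d/(r-1)$ is optimal (Remark \ref{rmq:count}). For integer $r$, an example of Burguet shows that the factor $1/r$ in Corollaries \ref{cor:R} and \ref{cor:1d} is optimal too, and for Corollary \ref{cor:R} this holds in every dimension (Remark \ref{rmq:sharp}).

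Let us also delimit the results. For maps that are $\mathcal C^2$ on all of $M$, the hypotheses of \cite{ABV,Pin} imply $\Lambda>0$, because i) and ii) make the average penalty in \eqref{eq:Phi} tend to zero as $L\to\infty$. Those papers also allow points where $f$ is not differentiable, and we do not. Further, when $d\ge2$, the number $\lambda(x)$ may be smaller than $\limsup_n\frac1n\log s_d(D_xf^n)$. We make no claim under the sole assumption that this last quantity is positive.

\medskip
We now outline the proof, which uses neither reparametrizations nor the entropy formula. In section \ref{sec:LY}, we split the transfer operator of an iterate $g=f^p$ according to the sizes of $m_p$ and of the Jacobian. Each piece satisfies a Lasota--Yorke inequality whose coefficient is comparable to a power of $e^{-\Phi_{p,L}}$, with a constant independent of $p$. In section \ref{sec:times}, we pick $x$ at random and observe only these sizes along its orbit. We call $n$ a \emph{regular time} if the conditional density of $g^nx$, given the observations, lies in a fixed compact subset of $L^1$. Conditioning makes densities less regular, but it costs only $O(\log p)$ per step on average, while the expansion gains a multiple of $p$. Hence regular times have positive upper density. In section \ref{sec:proof}, we deduce Theorem \ref{thm:main} by a martingale argument and the Sobolev inequality. Section \ref{sec:cons} contains the proofs of the other statements.

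Several ideas come from earlier work. Sorting orbits by the size of the derivative, paying the power $1/(r-1)$ for small derivatives, and seeking a positive density of good times are all taken from \cite{Bur24,Del}. The use of Taylor polynomials and semi-algebraic bounds is due to Yomdin \cite{Yom}. Variation estimates for transfer operators go back to Lasota and Yorke \cite{LY}; see \cite{GB} for higher dimension and \cite{Kel85} for H\"older weights. The recursion in section \ref{sec:times} resembles Chernov's growth lemma \cite{Che}, and section \ref{ssec:ac} uses the idea of the Neveu decomposition \cite{Kre}.

\section{A Lasota--Yorke inequality for each size of the derivative}\label{sec:LY}

From now on we assume that $M$ has no boundary. This is no restriction for Theorem \ref{thm:main}. Indeed, one can extend the metric to the double $M'$ of $M$, and extend $f$ to a $\mathcal C^r$ map from a neighborhood of $M$ to $M'$. Precomposing with a smooth map from $M'$ into this neighborhood that is the identity on $M$ gives a $\mathcal C^r$ map of $M'$ extending $f$. The functions $\Lambda_{p,L}$ are unchanged on $M$, and a measure whose basin meets $M$ is supported in $M$.

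We put
$$\alpha=r-1,\qquad\theta=\frac{r-1}{2r}.$$
In sections \ref{sec:LY} to \ref{sec:proof}, the letter $C$ denotes constants that depend only on $M$, on $r$ and on the embedding and charts fixed below. They never depend on the map.

\subsection{A fractional seminorm}\label{ssec:seminorm}

By Nash's theorem, we may regard $M$ as a Riemannian submanifold of some $\bbR^{d'}$. Fix finitely many smooth embeddings $h_i:[-3,3]^d\to M$ and a smooth partition of unity $(\rho_i)$, with $\rho_i$ supported in $h_i([-1,1]^d)$. For $g:M\to M$, let $\|g\|_{\mathcal C^r}$ be the maximum of $1$ and of the $\mathcal C^r$ norms of the maps $g\circ h_i:[-3,3]^d\to\bbR^{d'}$.

Write $\|\cdot\|_1$ for the norm of $L^1=L^1(\Leb)$. For a Lipschitz function $u$ on $M$, let $V(u)=\int|\nabla u|\,d\Leb$. For $\varphi\in L^1$ and $t>0$, define
$$K(t,\varphi)=\inf_{u\text{ Lipschitz}}\big(\|\varphi-u\|_1+tV(u)\big),\qquad[\varphi]=\sup_{t>0}t^{-\theta}K(t,\varphi).$$
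This is the $K$-functional of real interpolation. For each $t$, the function $K(t,\cdot)$ is a seminorm bounded by $\|\cdot\|_1$, so it is continuous on $L^1$. If $\varphi$ is Lipschitz, then $K(t,\varphi)\le\min(\|\varphi\|_1,tV(\varphi))$, so $[\varphi]<\infty$. For $0<\eps\le1$, set
$$\cK_\eps=\{\varphi\in L^1\mid\varphi\ge0,\ \|\varphi\|_1\le1,\ [\varphi]\le\eps^{-\theta}\}.$$

\begin{lem}\label{lem:K}
The set $\cK_\eps$ is convex and compact in $L^1$. If $\varphi\in\cK_\eps$ and $\int_U\varphi\,d\Leb\ge3/4$ for a Borel set $U$, then $\Leb(U)\ge\eps^d/C$.
\end{lem}

\begin{proof}
The set is convex and closed by the properties of $K$. For $\varphi\in\cK_\eps$ and $t>0$, there is a Lipschitz function $u$ with
$$\|\varphi-u\|_1+tV(u)\le2(t/\eps)^\theta.$$
So $\cK_\eps$ lies within distance $2(t/\eps)^\theta$ of a bounded subset of $W^{1,1}(M)$, which is relatively compact in $L^1$ by the Rellich--Kondrachov theorem. As $t$ is arbitrary, $\cK_\eps$ is totally bounded, hence compact.

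Now take $t=8^{-1/\theta}\eps$. Then $\|\varphi-u\|_1\le1/4$ and $\|u\|_1+V(u)\le C/\eps$. The H\"older inequality and the Sobolev embedding $W^{1,1}\subset L^{d/(d-1)}$ (the latter space being $L^\infty$ if $d=1$) give
$$\frac12\le\int_U|u|\,d\Leb\le\Leb(U)^{1/d}\,\frac C\eps.\qedhere$$
\end{proof}

\subsection{Splitting the transfer operator}

Let $g:M\to M$ be a $\mathcal C^r$ map. Let $A(x)$ be the $d'\times d'$ matrix obtained by projecting orthogonally onto $T_xM$ and then applying $D_xg$. Its singular values are those of $D_xg$, followed by zeros. For any $d'\times d'$ matrix $B$, put
$$m(B)=s_d(B),\qquad J(B)=s_1(B)\cdots s_d(B).$$
We abbreviate $m(x)=m(A(x))$ and $J(x)=J(A(x))$. Thus $J$ is the Jacobian of $g$, and the critical set is $\{J=0\}=\{m=0\}$.

The map $A\circ h_i$ is the product of $D(g\circ h_i)$ with a fixed smooth matrix function. By Taylor's formula, there is therefore a number $H$ with $1\le H\le C\|g\|_{\mathcal C^r}$ such that
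\begin{equation}\label{eq:taylor}
\|A(h_i(y))-P_{i,y_0}(y)\|\le H\,|y-y_0|_\infty^\alpha\qquad\text{for all }y,y_0\in[-3,3]^d,
\end{equation}
where $P_{i,y_0}$ is the Taylor polynomial of $A\circ h_i$ at $y_0$, of degree at most $\lfloor\alpha\rfloor$, and $\|\cdot\|$ is the operator norm.

Let $\tau(t)$ be equal to $2t-1$ on $[\frac12,1]$, to $2-t$ on $[1,2]$, and to $0$ elsewhere. Then $\sum_{k\in\bbZ}\tau(2^{-k}t)=1$ for $t>0$. For a \emph{label} $a=(k,l)\in\bbZ^2$, define
$$\psi_a(x)=\tau(2^{-k}m(x))\,\tau(2^{-l}J(x)),\qquad
\cL_a\varphi(y)=\sum_{gx=y,\ J(x)\ne0}\frac{\psi_a(x)\varphi(x)}{J(x)}.$$
The functions $\psi_a$ vanish on the critical set and add up to $1$ outside it. By the area formula, for $\varphi\in L^1$ and $u$ bounded and measurable,
\begin{equation}\label{eq:dual}
\int u\,\cL_a\varphi\,d\Leb=\int(u\circ g)\,\psi_a\,\varphi\,d\Leb .
\end{equation}

Finally, fix a parameter $c\ge0$ and put
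\begin{equation}\label{eq:eps}
\eps=\Big(\frac{e^{-c}}{8dH}\Big)^{1/\alpha}\le1,\qquad
\gamma_a=2^{-k}\max\Big(1,(e^{-c}2^{-k})^{1/\alpha}\Big).
\end{equation}
The rest of this section is devoted to the following estimate.

\begin{prop}\label{prop:LY}
There is a constant $C_0\ge1$, independent of $g$ and $c$, such that for every label $a$ and every $\varphi\in L^1$,
$$[\cL_a\varphi]\le C_0\,\gamma_a^\theta\,\big([\varphi]+\eps^{-\theta}\|\varphi\|_1\big).$$
\end{prop}

\subsection{Approximating the weight}

Fix $a=(k,l)$. The weight $\psi_a/J$ of the operator $\cL_a$, extended by zero on the critical set, is equal to $F\circ A$, where
$$F(B)=2^{-l}\,G\big(2^{-k}m(B),2^{-l}J(B)\big),\qquad G(s,t)=\frac{\tau(s)\tau(t)}t,\quad G(s,0)=0.$$
The function $G$ is Lipschitz and semi-algebraic, with values in $[0,1]$. We need two properties of $F$.

\begin{lem}\label{lem:F}
\begin{itemize}
\item[i)] Let $0\le\eta\le1/(8d)$ and $\|B-B'\|\le\eta2^k$. Then $|F(B)-F(B')|\le C\eta2^{-l}$. If $F(B)$ or $F(B')$ is non-zero, then both matrices satisfy $m\ge2^{k-2}$ and $J\le2^{l+2}$.
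\item[ii)] If $P$ is a matrix-valued polynomial of one real variable, of degree at most $\lfloor\alpha\rfloor$, then $F\circ P$ has total variation at most $C2^{-l}$.
\end{itemize}
\end{lem}

\begin{proof}
For i), we may assume $F(B)\ne0$, so that $m(B)>2^{k-1}$ and $J(B)<2^{l+1}$. Singular values are $1$-Lipschitz for the operator norm. Hence, for $j\le d$,
$$|s_j(B')-s_j(B)|\le\eta2^k\le2\eta\,s_j(B).$$
It follows that $m(B')\ge2^{k-2}$ and that
$$|J(B')-J(B)|\le\big((1+2\eta)^d-1\big)J(B)\le4d\eta\,J(B)\le J(B)/2.$$
So $J(B')\le2^{l+2}$, and the two arguments of $G$ change by at most $\eta$ and $8d\eta$. This proves i).

For ii), we use the following uniform finiteness theorem \cite[Chapter 3]{vdD}: in a semi-algebraic family of subsets of $\bbR$, the number of connected components is bounded. Singular values are semi-algebraic functions of the matrix. So the level sets
$$\big\{t\in\bbR\mid G\big(z_1m(P(t)),z_2J(P(t))\big)=z_3\big\}$$
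form a semi-algebraic family, whose parameters are $z_1,z_2,z_3$ and the coefficients of $P$. Each of them thus has at most $C$ components. Only countably many level sets of a given function can contain a non-trivial interval, so almost every level set of $2^lF\circ P$ has at most $C$ points. The total variation of a continuous function is the integral of the cardinality of its level sets (Banach's indicatrix formula). Since $2^lF\circ P$ takes values in $[0,1]$, its variation is at most $C$.
\end{proof}

When $r<2$, the weight $F\circ A$ may have unbounded variation. We therefore approximate it at a sequence of scales. For a Lipschitz function $u$, write $V_\eps(u)=V(u)+\eps^{-1}\|u\|_1$.

\begin{lem}\label{lem:W}
For each integer $j\ge0$, there is a Lipschitz function $W_j:M\to[0,2^{-l}]$ such that
\begin{itemize}
\item[i)] $W_j$ is supported in the compact set $\{m\ge2^{k-2},\ J\le2^{l+2}\}$;
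\item[ii)] $|W_j-F\circ A|\le C2^{-l}2^{-j\alpha}$;
\item[iii)] $\int|\nabla W_j|\,|u|\,d\Leb\le C\,2^{k-l}\,2^j\gamma_a\,V_\eps(u)$ for every Lipschitz function $u$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\sigma=2^{-j}\eps\min(1,(e^c2^k)^{1/\alpha})$. By \eqref{eq:eps},
\begin{equation}\label{eq:sigma}
\sigma\le\eps\le1,\qquad\eps/\sigma=2^k2^j\gamma_a,\qquad H\sigma^\alpha\le\frac{2^{-j\alpha}}{8d}\,2^k.
\end{equation}
For $z\in\bbZ^d$, let $\beta_z(y)=\prod_{e=1}^d\max(0,1-|y_e/\sigma-z_e|)$. These functions form a partition of unity on $\bbR^d$, and $\beta_z$ is supported in the cube $Q_z=\sigma z+[-\sigma,\sigma]^d$. We keep only those $z$ for which $Q_z$ meets $[-1,1]^d$; these cubes lie in $[-3,3]^d$. Define
$$W^i(y)=\rho_i(h_i(y))\sum_z\beta_z(y)\,F\big(P_{i,\sigma z}(y)\big),\qquad W_j=\sum_iW^i\circ h_i^{-1},$$
each term being extended by zero. The function $W_j$ is Lipschitz by Lemma \ref{lem:F}.i).

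By \eqref{eq:taylor} and \eqref{eq:sigma}, $W_j(x)$ is a convex combination of values $F(B)$ with $\|B-A(x)\|\le\eta2^k$, where $\eta=2^{-j\alpha}/(8d)$. So Lemma \ref{lem:F}.i) gives i) and ii).

For iii), let $I\subset[-2,2]^d$ be a segment of length $\eps$, parallel to the $e$-th coordinate axis. It meets at most $C\eps/\sigma$ cubes $Q_z$. Along $I$, each function $(\rho_i\circ h_i)\beta_z$ is bounded by $1$ and has variation at most $C$. Each function $F\circ P_{i,\sigma z}$ is bounded by $2^{-l}$ and has variation at most $C2^{-l}$, by Lemma \ref{lem:F}.ii). Hence $\int_I|\partial_eW^i|\le C2^{-l}\eps/\sigma$. On the other hand, $\tilde u=u\circ h_i$ satisfies
$$\sup_I|\tilde u|\le\int_I\big(|\partial_e\tilde u|+\eps^{-1}|\tilde u|\big).$$
Multiplying these two bounds gives
$$\int_I|\partial_eW^i|\,|\tilde u|\le C2^{-l}\frac\eps\sigma\int_I\big(|\partial_e\tilde u|+\eps^{-1}|\tilde u|\big).$$
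On each line parallel to the $e$-th axis, we cover the part lying in $[-1,1]^d$ by consecutive segments of length $\eps$, and add up these inequalities. We then integrate over the other coordinates and sum over $e$ and $i$. This yields $\int|\nabla W_j|\,|u|\,d\Leb\le C2^{-l}(\eps/\sigma)V_\eps(u)$, which is iii) by \eqref{eq:sigma}.
\end{proof}

\subsection{Proof of the inequality}

\begin{proof}[Proof of Proposition \ref{prop:LY}]
Let $T_j\varphi(y)=\sum_{gx=y}W_j(x)\varphi(x)$. Put $\Delta_0=T_0$ and $\Delta_j=T_j-T_{j-1}$ for $j\ge1$. We have $J\le2^{l+2}$ on the supports of $F\circ A$ and of all the $W_j$. So the area formula and Lemma \ref{lem:W}.ii) give
\begin{equation}\label{eq:L1}
\|\Delta_j\varphi\|_1\le C2^{-j\alpha}\|\varphi\|_1,\qquad\cL_a\varphi=\sum_{j\ge0}\Delta_j\varphi\quad\text{in }L^1.
\end{equation}

Let $u$ be Lipschitz. The support of $W_ju$ is a compact set on which $g$ is a local diffeomorphism. Near any point, $T_ju$ is thus a finite sum of compositions of $W_ju$ with local inverses of $g$. Therefore $T_ju$ is Lipschitz and, almost everywhere,
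$$|\nabla T_ju|(y)\le\sum_{gx=y,\ J(x)\neq0}\frac{|\nabla(W_ju)|(x)}{m(x)}.$$
We integrate, and use the area formula, Lemma \ref{lem:W} and the inequality $2^{-k}\le\gamma_a$:
$$V(T_ju)\le2^{l-k+4}\int\big(W_j|\nabla u|+|\nabla W_j|\,|u|\big)\,d\Leb\le C2^j\gamma_aV_\eps(u).$$
The same bound holds for $V(\Delta_ju)$. Now fix $t>0$, let $t_j=t\,2^{jr}\gamma_a$, and take $\Delta_ju$ as a competitor in the definition of $K(t,\Delta_j\varphi)$. Since $r=1+\alpha$, we get
\begin{equation}\label{eq:Kj}
K(t,\Delta_j\varphi)\le C2^{-j\alpha}\inf_u\big(\|\varphi-u\|_1+t_jV_\eps(u)\big).
\end{equation}

This infimum is at most $2t_j^\theta([\varphi]+\eps^{-\theta}\|\varphi\|_1)$. If $t_j\ge\eps$, this is seen by taking $u=0$. If $t_j<\eps$, then
$$t_j\eps^{-1}\|u\|_1\le\|\varphi-u\|_1+(t_j/\eps)^\theta\|\varphi\|_1,$$
so the infimum is at most $2K(t_j,\varphi)+(t_j/\eps)^\theta\|\varphi\|_1$, and the bound follows again. As $r\theta=\alpha/2$, inequality \eqref{eq:Kj} becomes
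$$K(t,\Delta_j\varphi)\le C\,2^{-j\alpha/2}\,t^\theta\gamma_a^\theta\big([\varphi]+\eps^{-\theta}\|\varphi\|_1\big).$$
We conclude by summing over $j$, using \eqref{eq:L1} and the continuity of the seminorm $K(t,\cdot)$.
\end{proof}

\section{Positive density of regular times}\label{sec:times}

\subsection{Choice of the iterate}\label{ssec:iterate}

For $c\ge0$, let $\Theta_c(t)=\min\big(t,\frac{rt+c}{r-1}\big)$. This function is non-decreasing and $\frac r{r-1}$-Lipschitz, and we have
\begin{equation}\label{eq:Theta}
\Phi_{p,L}=\Theta_{pL}(\log m_p),\qquad-\log\gamma_a=\Theta_c(k\log2).
\end{equation}

\begin{lem}\label{lem:mult}
For all integers $p,q\ge1$ and all $L\ge0$, we have $\Lambda_{qp,L}\ge\Lambda_{p,L}$ and $\lambda_{qp}\ge\lambda_p$.
\end{lem}

\begin{proof}
We have $\log m_{qp}\ge\sum_{i<q}\log m_p\circ f^{ip}$ and $\Theta_{c+c'}(t+t')\ge\Theta_c(t)+\Theta_{c'}(t')$. Hence $\Phi_{qp,L}\ge\sum_{i<q}\Phi_{p,L}\circ f^{ip}$. The functions $\log m_p$ and $\Phi_{p,L}$ are bounded from above, so the upper limits defining $\lambda_p$ and $\Lambda_{p,L}$ do not change when $n$ is restricted to multiples of $q$. Both inequalities follow.
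\end{proof}

Fix $p$, $L$ and $\delta>0$, and let $b_0\ge1$ be an integer with $\|Df\|_\infty\le2^{b_0}$. By Lemma \ref{lem:mult}, replacing $p$ by a multiple can only enlarge the set
$$E=\{\Lambda_{p,L}>\delta\}.$$
So we may and do assume that
\begin{equation}\label{eq:p}
\theta p\delta>\log(12dC_0)+3\log(pb_0+2).
\end{equation}
We apply section \ref{sec:LY} with $g=f^p$ and $c=pL$, which determines $\eps$. We write $\Phi=\Phi_{p,L}$ and $b=pb_0+1$, so that $m=m_p$ and $\|Dg\|_\infty\le2^{b-1}$. Observe that $D_xf^n$ is invertible for all $x\in E$ and all $n$, since otherwise $\Lambda_{p,L}(x)=-\infty$.

Let $\cA$ be the set of labels $a$ for which $\psi_a$ is not identically zero. The next lemma says that a label is cheap to specify.

\begin{lem}\label{lem:labels}
Every $a=(k,l)\in\cA$ has $k<b$, and the numbers $\pi(a)=\frac1{4d(b-k)^3}$ satisfy $\sum_{a\in\cA}\pi(a)\le1$. If $\psi_a(x)>0$, then
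$$b-k\le b+1-\frac{\Phi(x)}{\log2}\qquad\text{and}\qquad-\theta\log\gamma_a\ge\theta\,\Phi(x)-\frac{\log2}2.$$
\end{lem}

\begin{proof}
If $\psi_a(x)>0$, then $|\log_2m(x)-k|<1$ and $|\log_2J(x)-l|<1$. Since $m\le2^{b-1}$ and $m^d\le J\le2^{d(b-1)}$, we get $k<b$ and $d(k-1)\le l\le d(b-1)$. So at most $2d(b-k)$ values of $l$ occur for a given $k$, and $\sum_a\pi(a)\le\frac12\sum_{n\ge1}n^{-2}<1$. The first inequality comes from $\Phi\le\log m$. The second comes from \eqref{eq:Theta}, because $\theta\Theta_c$ is $\frac12$-Lipschitz.
\end{proof}

\subsection{Random itineraries}

Add to $\cA$ a symbol $*$, and let $\psi_*$ be the indicator function of the critical set of $g$. Given a Lipschitz probability density $\varphi_0$, we define a probability $\bbP$ on $M\times(\cA\cup\{*\})^{\mathbb N}$ as follows. The point $x$ has law $\varphi_0\Leb$. Conditionally on $x$, the symbols $a_0,a_1,\dots$ are independent, and $a_i=a$ with probability $\psi_a(g^ix)$.

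Let $w_n=a_0\cdots a_{n-1}$, and let $\cF_n$ be the $\sigma$-algebra generated by $w_n$. We identify a word $w$ of length $n$ with the event $\{w_n=w\}$. For $w=a_0\cdots a_{n-1}\in\cA^n$, put
$$\varphi_w=\cL_{a_{n-1}}\cdots\cL_{a_0}\varphi_0.$$
Iterating \eqref{eq:dual}, we obtain for every Borel set $U$
\begin{equation}\label{eq:law}
\bbP(w\text{ and }g^nx\in U)=\int_U\varphi_w\,d\Leb.
\end{equation}
Thus $\bbP(w)=\|\varphi_w\|_1$, and $\varphi_w/\bbP(w)$ is the density of $g^nx$ conditionally on $w$.

\begin{definition}[Regular time]
A word $w\in\cA^n$ is \emph{regular} if $\bbP(w)>0$ and $\varphi_w/\bbP(w)\in\cK_\eps$. An integer $n$ is a \emph{regular time} if the word $w_n$ is regular.
\end{definition}

\begin{prop}\label{prop:dens}
For any choice of $\varphi_0$, almost surely on the event $\{x\in E\}$, the set of regular times has positive upper density.
\end{prop}

\begin{proof}
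Almost surely on $\{x\in E\}$, we have $a_n\in\cA$, $\psi_{a_n}(g^nx)>0$ and $\bbP(w_n)>0$ for all $n$. Here $\bbP(w_n)$ is the probability of the word that has been observed. Put
$$Y_n=1+\eps^\theta\frac{[\varphi_{w_n}]}{\bbP(w_n)},\qquad
\xi_n=C_0\,\gamma_{a_n}^\theta\,\frac{\bbP(w_n)}{\bbP(w_{n+1})}.$$
Then $Y_0$ is finite, $Y_n\ge1$, and $n$ is regular exactly when $Y_n\le2$. Proposition \ref{prop:LY} reads
$$Y_{n+1}-1\le\xi_nY_n.$$
If $n+1$ is not regular, this gives $Y_{n+1}\le2(Y_{n+1}-1)\le2\xi_nY_n$. If $n+1$ is regular, we use instead that $\xi_n\ge\gamma_{a_n}^\theta\ge2^{-b}$, which gives $Y_{n+1}\le2\le2^b\cdot2\xi_nY_n$. Let $N_n$ be the number of regular times in $\{1,\dots,n\}$. Multiplying these inequalities, we find
$$1\le Y_n\le Y_0\,2^{bN_n}\,\frac{(2C_0)^n}{\bbP(w_n)}\prod_{i<n}\gamma_{a_i}^\theta .$$
By Lemma \ref{lem:labels}, it follows that
\begin{equation}\label{eq:Nn}
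N_n\,b\log2\ge\theta\sum_{i<n}\Phi(g^ix)-n\log(2\sqrt2\,C_0)+\log\bbP(w_n)-\log Y_0.
\end{equation}

It remains to bound $\bbP(w_n)$ from below. For $w=a_0\cdots a_{n-1}\in\cA^n$, let $\pi(w)=\prod_i\pi(a_i)$. The words $w\in\cA^n$ with $\bbP(w)<\pi(w)/n^2$ have total probability at most $1/n^2$. By the Borel--Cantelli lemma, almost surely on $\{x\in E\}$, we have $\bbP(w_n)\ge\pi(w_n)/n^2$ for all large $n$.

Since $x\in E$, there are infinitely many $n$ with $\sum_{i<n}\Phi(g^ix)\ge np\delta$. Write $a_i=(k_i,l_i)$. For such $n$, Lemma \ref{lem:labels} shows that the average of $b-k_i$ over $i<n$ is at most $b+1$. By concavity of the logarithm,
$$-\frac1n\log\pi(w_n)=\log(4d)+\frac3n\sum_{i<n}\log(b-k_i)\le\log(4d)+3\log(b+1).$$
We insert this in \eqref{eq:Nn} and use $8\sqrt2<12$:
$$b\log2\cdot\limsup_{n\to\infty}\frac{N_n}n\ge\theta p\delta-\log(12dC_0)-3\log(pb_0+2).$$
The right-hand side is positive by \eqref{eq:p}.
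\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We keep the notation of section \ref{sec:times}.

\subsection{Absolute continuity}\label{ssec:ac}

Among the finite absolutely continuous $f$-invariant measures, the zero measure included, choose one, $\mu_*$, for which the set
$$S=\{d\mu_*/d\Leb>0\}$$
has the largest Lebesgue measure. It is obtained as a weighted sum of a maximizing sequence. Every finite absolutely continuous invariant measure is carried by $S$, since otherwise adding it to $\mu_*$ would enlarge $S$.

\begin{lem}\label{lem:ac}
Let $\nu$ be a finite $g$-invariant measure, and let $\varphi\in L^1$ satisfy $0\le\varphi\,\Leb\le\nu$. Then $\varphi=0$ almost everywhere outside $S$.
\end{lem}

\begin{proof}
The measure $\bar\nu=\sum_{i<p}f^i_*\nu$ is $f$-invariant. Let $\bar\nu_{ac}+\bar\nu_s$ be its Lebesgue decomposition. The Lipschitz map $f$ sends null sets to null sets, so $f_*\bar\nu_s$ is singular. As $f_*\bar\nu_s\le\bar\nu$, we get $f_*\bar\nu_s\le\bar\nu_s$, and equality holds because the masses agree. Hence $\bar\nu_{ac}$ is invariant, and so it is carried by $S$. Finally, $\varphi\,\Leb\le\bar\nu_{ac}$.
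\end{proof}

\begin{prop}\label{prop:land}
Lebesgue-almost every point of $E$ has an iterate in $S$.
\end{prop}

\begin{proof}
Let $X$ be the set of points whose $f$-orbit never meets $S$, and take $\varphi_0=1$. We show that, almost surely on $\{x\in X\}$, the regular times have density zero. By Proposition \ref{prop:dens}, this implies $\Leb(E\cap X)=0$.

\medskip
\textbf{Part 1)} A uniform estimate.

We claim that for every $\eta>0$ there is an integer $N\ge1$ such that every word $w$ of positive probability, of any length $j$, satisfies
\begin{equation}\label{eq:window}
\sum_{i=j}^{j+N-1}\bbP(i\text{ is regular and }x\in X\mid w)\le\eta N.
\end{equation}
Suppose not. For each $N$, choose a word $w$, of length $j$, for which \eqref{eq:window} fails. This word has a regular extension, so it does not contain $*$. Define
$$\nu_N=\frac1N\sum_{i<N}g^i_*\Big(\frac{\varphi_w}{\bbP(w)}\Leb\Big),\qquad
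\varphi^{(N)}=\frac1N\sum_{w'}\frac{\varphi_{w'}}{\bbP(w)},$$
where $w'$ runs over the regular words that begin with $w$ and have length between $j$ and $j+N-1$. Then:
\begin{itemize}
\item[-] $\varphi^{(N)}\Leb\le\nu_N$, by \eqref{eq:law};
\item[-] $\int_{M\setminus S}\varphi^{(N)}d\Leb\ge\eta$, by \eqref{eq:law} and because $x\in X$ implies $g^ix\notin S$;
\item[-] $\varphi^{(N)}\in\cK_\eps$. Indeed, it is a combination of the functions $\varphi_{w'}/\bbP(w')\in\cK_\eps$ with non-negative coefficients of sum at most $1$, and $\cK_\eps$ is closed, convex and contains $0$.
\end{itemize}
By Lemma \ref{lem:K}, along a subsequence, $\varphi^{(N)}$ converges in $L^1$ to some $\varphi$ and $\nu_N$ converges weak-$*$ to some $\nu$. The measure $\nu$ is $g$-invariant, since $g_*\nu_N-\nu_N$ has norm at most $2/N$. In the limit, $0\le\varphi\,\Leb\le\nu$ and $\int_{M\setminus S}\varphi\,d\Leb\ge\eta$. This contradicts Lemma \ref{lem:ac}, and the claim is proved.

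\medskip
\textbf{Part 2)} An almost sure estimate.

Let $q_i=\bbP(x\in X\mid\cF_i)$. Let $\zeta_i=q_i$ if $i$ is a regular time, and $\zeta_i=0$ otherwise. Then $\zeta_i$ is $\cF_i$-measurable and lies in $[0,1]$. Fix $\eta$, take $N$ as in Part 1), and consider the block sums $Z_n=\sum_{i=nN}^{(n+1)N-1}\zeta_i$. The variable $Z_n$ is $\cF_{(n+1)N}$-measurable, and \eqref{eq:window} says that $\bbE(Z_n\mid\cF_{nN})\le\eta N$. We apply the strong law of large numbers for bounded martingale differences to $Z_n-\bbE(Z_n\mid\cF_{nN})$. It gives $\limsup_n\frac1n\sum_{i<n}\zeta_i\le\eta$ almost surely. As $\eta$ is arbitrary,
$$\frac1n\sum_{i<n}\zeta_i\longrightarrow0\qquad\text{almost surely}.$$
The martingale $(q_i)$ converges almost surely to $q_\infty=\bbP(x\in X\mid\bigvee_i\cF_i)$. This limit is almost surely positive on $\{x\in X\}$, because
$$\bbP(x\in X\text{ and }q_\infty=0)=\bbE(q_\infty\mathbf 1_{\{q_\infty=0\}})=0.$$
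So, almost surely on $\{x\in X\}$, the regular times have density zero.
\end{proof}

\subsection{Cover by the basins}

To obtain ergodic measures, and finitely many of them, we show that invariant sets meeting $E$ cannot be small.

\begin{lem}\label{lem:big}
If $U$ is a Borel set with $f(U)\subset U$ and $\Leb(U\cap E)>0$, then $\Leb(U)\ge\eps^d/C$.
\end{lem}

\begin{proof}
Approximating the normalized indicator function of $U\cap E$ in $L^1$, we find a Lipschitz probability density $\varphi_0$ with $\int_{U\cap E}\varphi_0\,d\Leb>3/4$. We use it to define $\bbP$. Consider the regular words that have no regular proper prefix. They define disjoint events, which cover $\{x\in E\}$ almost surely by Proposition \ref{prop:dens}. Since $\bbP(x\in U\cap E)>3/4$, one of these words, $w$, satisfies $\bbP(x\in U\mid w)>3/4$. As $g(U)\subset U$, formula \eqref{eq:law} shows that $\varphi_w/\bbP(w)$ has integral larger than $3/4$ over $U$. This function is in $\cK_\eps$, so Lemma \ref{lem:K} applies.
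\end{proof}

\begin{prop}\label{prop:cover}
There are at most $C\eps^{-d}$ ergodic expanding ACIPs that together describe Lebesgue-almost all points of $E$.
\end{prop}

\begin{proof}
In this proof, a Borel set $U$ is called invariant if $f^{-1}U=U$. Recall that $f^n$ is a local diffeomorphism at each point of $E$. Consequently,
\begin{equation}\label{eq:nonsing}
\Leb(Z)=0\quad\Longrightarrow\quad\Leb\Big(E\cap\bigcup_{n\ge0}f^{-n}Z\Big)=0.
\end{equation}

By Lemma \ref{lem:big}, a family of disjoint invariant sets, each meeting $E$ in positive measure, has at most $C\eps^{-d}$ members. Take such a family $U_1,\dots,U_\ell$ with $\ell$ maximal. By maximality, it covers $E$ up to a null set, and no $U_i$ splits into two invariant sets that both meet $E$ in positive measure.

The invariant sets $U\subset U_i$ with $\Leb(E\cap U_i\setminus U)=0$ form a class that is closed under countable intersections. So one of them minimizes $\mu_*(U)$, and we replace $U_i$ by it. Now let $U\subset U_i$ be any invariant set. Either $U$ or $U_i\setminus U$ belongs to the class above, so $\mu_*(U)$ is equal to $\mu_*(U_i)$ or to $0$.

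By Proposition \ref{prop:land}, almost every point of $E\cap U_i$ has an iterate in $S\cap U_i$. So $\Leb(S\cap U_i)>0$ by \eqref{eq:nonsing}, and thus $\mu_*(U_i)>0$. The normalized restriction $\mu_i$ of $\mu_*$ to $U_i$ is therefore an ergodic ACIP, and it is equivalent to the restriction of $\Leb$ to $S\cap U_i$.

By the theorems of Birkhoff and Oseledets, $\mu_i$ describes Lebesgue-almost every point of $S\cap U_i$. Using \eqref{eq:nonsing} again, almost every $x\in E\cap U_i$ has an iterate $f^nx$ that is described by $\mu_i$. Then $x\in\cB(\mu_i)$. Composing with the fixed invertible map $D_xf^n$ changes singular values only by bounded factors, so $\mu_i$ describes $x$. Finally, for such an $x$,
$$\chi_d(\mu_i)=\lim_{n\to\infty}\frac1{np}\log m_{np}(x)\ge\lambda_p(x)\ge\Lambda_{p,L}(x)>\delta,$$
so $\mu_i$ is expanding.
\end{proof}

The function $\Lambda_{p,L}$ is non-decreasing in $L$. Hence $\{\Lambda>0\}$ is the union of the sets $\{\Lambda_{p,L}>1/j\}$ over all positive integers $p$, $L$ and $j$, and each set $\{\Lambda_{p,L}>\delta\}$ is contained in one of these. Proposition \ref{prop:cover} thus proves both items of Theorem \ref{thm:main}. In particular, $f$ has an expanding ACIP if $\Leb(\Lambda>0)>0$.

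\subsection{Necessity of the condition}\label{ssec:converse}

Conversely, let $\mu$ be an expanding ACIP. The function $\log|\det Df|$ is bounded from above, and Birkhoff's theorem gives
$$\int\log|\det Df|\,d\mu=\int(\chi_1+\dots+\chi_d)\,d\mu>0.$$
So this function is $\mu$-integrable. Since $m_1\ge|\det Df|/\|Df\|_\infty^{d-1}$, the function $\log m_1$ is integrable too, and so is every $\log m_p$. By Kingman's theorem, $\frac1p\int\log m_p\,d\mu$ converges to $\int\chi_d\,d\mu>0$. Fix $p$ with $\int\log m_p\,d\mu>0$.

As $L\to\infty$, the integrable functions $\Phi_{p,L}$ increase to $\log m_p$. So $\int\Phi_{p,L}\,d\mu>0$ for some $L$. By Birkhoff's theorem for $f^p$, the set $\{\Lambda_{p,L}>0\}$ has positive $\mu$-measure, hence positive Lebesgue measure. This completes the proof of Theorem \ref{thm:main}. \qed

\section{Consequences and sharpness}\label{sec:cons}

\begin{proof}[Proof of Corollary \ref{cor:R}]
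Let $R_p=\frac1p\log^+\max_Mm_p$. The second expression in \eqref{eq:Phi} gives
\begin{equation}\label{eq:Rp}
\Lambda_{p,0}\ge\frac{r\lambda_p-R_p}{r-1}.
\end{equation}
Given $q$ and $\delta$, choose a multiple $p$ of $q$ with $R_p<R(f)+\delta$. By Lemma \ref{lem:mult} and \eqref{eq:Rp},
$$\{\lambda_q>R(f)/r+\delta\}\subset\{\Lambda_{p,0}>\delta\}.$$
We apply Theorem \ref{thm:main}, and take the union over $q$ and $\delta$ for the first assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:1d}]
Let $x$, $(n_k)$ and $\nu$ be as in the statement, and let $\kappa=\lim_k\frac1{n_k}\log|(f^{n_k})'(x)|$. The function $\max(\log|f'|,-L)$ is continuous. Averaging the second expression in \eqref{eq:Phi} along $(n_k)$ therefore gives
$$(r-1)\,\Lambda_{1,L}(x)\ge r\kappa-\int\max(\log|f'|,-L)\,d\nu .$$
As $L\to\infty$, the right-hand side tends to $r\kappa-\int\log|f'|\,d\nu>0$. So $\Lambda(x)>0$, and Theorem \ref{thm:main} applies.
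\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
Given $\delta>0$, apply Corollary \ref{cor:R} with $\delta/2$ and with $r$ so large that $R(f)/r<\delta/2$. This gives the first two assertions. The last one follows from them and from Theorem \ref{thm:main}, since $\lambda\ge\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
The inclusion in the statement follows from \eqref{eq:Rp}. The multiple of $p$ required in \eqref{eq:p} depends only on $M$, $r$, $p$, $\delta$ and $\Gamma$; we still call it $p$. Distinct measures have disjoint basins. By Proposition \ref{prop:cover} and \eqref{eq:eps}, the number we want to bound is thus at most
$$C\eps^{-d}\le C\big(e^{pL}\|f^p\|_{\mathcal C^r}\big)^{d/(r-1)}.$$
We now use the composition estimate \cite[Theorem A.8]{Hor}. For $\mathcal C^r$ maps $u$ and $v$ defined on compact convex sets, with $v$ taking values in the domain of $u$, it states that
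$$\|u\circ v\|_{\mathcal C^r}\le C\big(\|u\|_{\mathcal C^r}\|v\|_{\mathcal C^1}^r+\|u\|_{\mathcal C^1}\|v\|_{\mathcal C^r}+\|u\|_{\mathcal C^0}\big).$$
Take $v=f^n\circ h_i$. Take for $u$ the extension of $f$ to a ball of $\bbR^{d'}$ given by a fixed tubular neighborhood and a fixed cutoff function. By induction on $n$, we get $\|f^p\|_{\mathcal C^r}\le C'\|f\|_{\mathcal C^r}$, where $C'$ depends only on $M$, $r$, $p$ and $\Gamma$.
\end{proof}

\begin{rmq}\label{rmq:sharp}
For each integer $r>1$, Burguet \cite{Bur20} constructed a $\mathcal C^r$ interval map $f_0$ and a set $E_0$ of positive measure, contained in the basin of a Dirac measure, on which $\chi=R(f_0)/r>0$. So the factor $1/r$ in Corollaries \ref{cor:R} and \ref{cor:1d} cannot be lowered, and the inequalities must be strict. For $d\ge2$, let $f(x,y)=(f_0(x),Ny)$ on $[0,1]\times\mathbb T^{d-1}$, where $N\ge\|f_0'\|_\infty$ is an integer. Then $m_p(x,y)=|(f_0^p)'(x)|$. Hence $\lambda=R(f)/r$ on $E_0\times\mathbb T^{d-1}$, and no point of this set is in the basin of an ACIP.
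\end{rmq}

\begin{rmq}\label{rmq:count}
Let $u:\bbR\to\bbR$ be a smooth map with $u(x+1)=u(x)+1$, which preserves $[\frac14,\frac34]$ and is affinely conjugate there to $x\mapsto4x(1-x)$. Let $f_N$ act on $\mathbb T^d$ by $x\mapsto u(Nx)/N$ in each coordinate. Then $\|Df_N\|_\infty$ does not depend on $N$, and $\|f_N\|_{\mathcal C^r}=O(N^{r-1})$. The map $f_N$ has $N^d$ invariant cubes, on each of which it is a rescaled copy of one and the same map. Each cube carries an ergodic ACIP, a product of mixing measures, with all exponents equal to $\log2$. By section \ref{ssec:converse}, there are $p$, $L$ and $\delta$, independent of $N$, such that all these measures charge $\{\Lambda_{p,L}>\delta\}$. So the power $d/(r-1)$ in Proposition \ref{prop:count} cannot be lowered.
\end{rmq}

\begin{thebibliography}{99}
\addcontentsline{toc}{section}{References}

\bibitem{ABV} J. F. Alves, C. Bonatti, M. Viana, \emph{SRB measures for partially hyperbolic systems whose central direction is mostly expanding}, Invent. Math. 140 (2000).

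\bibitem{BB} S. Ben Ovadia, D. Burguet, \emph{Generalized $u$-Gibbs measures for $C^\infty$ diffeomorphisms}, arXiv:2506.18238.

\bibitem{Bur20} D. Burguet, \emph{Entropy of physical measures for $C^\infty$ dynamical systems}, Comm. Math. Phys. 375 (2020); arXiv:1812.04308.

\bibitem{Bur24} D. Burguet, \emph{SRB measures for $C^\infty$ surface diffeomorphisms}, Invent. Math. 235 (2024).

\bibitem{BCS} J. Buzzi, S. Crovisier, O. Sarig, \emph{On the existence of SRB measures for $C^\infty$ surface diffeomorphisms}, Int. Math. Res. Not. (2023).

\bibitem{Che} N. Chernov, \emph{Statistical properties of piecewise smooth hyperbolic systems in high dimensions}, Discrete Contin. Dyn. Syst. 5 (1999).

\bibitem{Del} A. Delplanque, \emph{Hyperbolic absolutely continuous invariant measures for $\mathcal C^r$ one-dimensional maps}, arXiv:2410.23021.

\bibitem{DL} A. Delplanque, H. Li, \emph{Strong positive recurrence for strongly entropy expanding maps}, arXiv:2610.29814.

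\bibitem{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge University Press, 1998.

\bibitem{GB} P. G\'ora, A. Boyarsky, \emph{Absolutely continuous invariant measures for piecewise expanding $C^2$ transformations in $\bbR^N$}, Israel J. Math. 67 (1989).

\bibitem{Hor} L. H\"ormander, \emph{The boundary problems of physical geodesy}, Arch. Rational Mech. Anal. 62 (1976).

\bibitem{Kel85} G. Keller, \emph{Generalized bounded variation and applications to piecewise monotonic transformations}, Z. Wahrsch. Verw. Gebiete 69 (1985).

\bibitem{Kel90} G. Keller, \emph{Exponents, attractors and Hopf decompositions for interval maps}, Ergodic Theory Dynam. Systems 10 (1990).

\bibitem{Kre} U. Krengel, \emph{Ergodic theorems}, de Gruyter, 1985.

\bibitem{LY} A. Lasota, J. A. Yorke, \emph{On the existence of invariant measures for piecewise monotonic transformations}, Trans. Amer. Math. Soc. 186 (1973).

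\bibitem{Led} F. Ledrappier, \emph{Some properties of absolutely continuous invariant measures on an interval}, Ergodic Theory Dynam. Systems 1 (1981).

\bibitem{Pin} V. Pinheiro, \emph{Sinai--Ruelle--Bowen measures for weakly expanding maps}, Nonlinearity 19 (2006); arXiv:math/0503433.

\bibitem{Rue} D. Ruelle, \emph{Ergodic theory of differentiable dynamical systems}, Publ. Math. IH\'ES 50 (1979).

\bibitem{Sol} J. Solano, \emph{Non-uniform hyperbolicity and existence of absolutely continuous invariant measures}, arXiv:1212.3820.

\bibitem{Via} M. Viana, \emph{Dynamics: a probabilistic and geometric perspective}, Proc. ICM Berlin, Doc. Math. Extra Vol. I (1998).

\bibitem{Yom} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).

\end{thebibliography}

\section*{Index of notations}
\addcontentsline{toc}{section}{Index of notations}

\begin{tabular}{ll}
$m_p$, $\Phi_{p,L}$ & smallest expansion of $f^p$, and its penalized logarithm \eqref{eq:Phi}\\
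$\lambda_p$, $\Lambda_{p,L}$ & upper averages of $\frac1p\log m_p$ and $\frac1p\Phi_{p,L}$ along orbits of $f^p$\\
$\alpha$, $\theta$ & $r-1$ and $(r-1)/(2r)$\\
$[\varphi]$, $\cK_\eps$ & fractional seminorm and compact set of densities (section \ref{ssec:seminorm})\\
$m$, $J$ & smallest expansion and Jacobian of $g$\\
$\psi_a$, $\cL_a$ & cutoff and transfer operator of the label $a=(k,l)$\\
$\eps$, $\gamma_a$ & scale and Lasota--Yorke coefficient \eqref{eq:eps}\\
$E$ & the set $\{\Lambda_{p,L}>\delta\}$ (section \ref{ssec:iterate})\\
$w_n$, $\varphi_w$ & random itinerary, and density attached to a word \eqref{eq:law}\\
$\mu_*$, $S$ & maximal absolutely continuous invariant measure and its carrier
\end{tabular}

\end{document}
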